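\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REL}{\mathrm{REL}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Determinant Maximization under All Matroids:\\ the Sharp Integrality Gap and a Matching Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

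\begin{abstract}
Given vectors in $\R^d$ and a matroid of rank $k$ on them, determinant maximization asks for a base of largest determinant. Let $s=\min(k,d)$. For every fixed $\varepsilon>0$, we give a randomized polynomial-time $(e+\varepsilon)^s$-approximation for every matroid. This improves the recent $e^{2s+o(s)}$ bound, and the base $e$ is the best known even for a cardinality constraint. We also determine the integrality gap of the standard geometric relaxation: over all matroids and all Lorentzian objectives of degree $k$, it is exactly $k^k/k!$. The proof pays this factor once, at the start, and then rounds with no further loss. A topological argument on the faces of the base polytope shows that such a rounding exists.
\end{abstract}

\section{Introduction}

Let $A\in\R^{n\times n}$ be a positive semidefinite (PSD) matrix of rank $d$, the Gram matrix of vectors $v_1,\dots,v_n\in\R^d$, and let $M$ be a matroid of rank $k$ on $[n]$. For $k\le d$, \emph{subdeterminant maximization} asks for a base $B$ maximizing $\det(A_{B,B})$. For $k\ge d$, \emph{$D$-optimal design} asks for a base maximizing $\det(\sum_{j\in B}v_jv_j^\top)$. Put $s=\min(k,d)$. By Cauchy--Binet, both objectives equal $g(\one_B)$, where
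\begin{equation}\label{eq:g}
g(x)=\sum_{|S|=s}\det(A_{S,S})\prod_{j\in S}x_j .
\end{equation}
We write $\OPT=\max_B g(\one_B)$.

For uniform matroids, Nikolov \cite{Nik15} gave an $e^{k+o(k)}$-approximation when $k\le d$, and Singh and Xie \cite{SX18} gave an $e^d$-approximation when $k\ge d$. No smaller base than $e$ is known, and some base larger than $1$ is unavoidable unless $\mathrm{P}=\mathrm{NP}$ \cite{CM13}.

For other matroids, the first results estimated $\OPT$ without finding a good base. Nikolov and Singh \cite{NS16} introduced a geometric max-min relaxation and bounded its gap by $e^k$ for partition matroids. This was extended to strongly Rayleigh matroids \cite{SV17,AO17}, with the same bound $e^k$ in \cite{AO17}. For arbitrary matroids, Anari, Oveis Gharan and Vinzant \cite{AOV18} proved the weaker bound $e^{2k}$.

\medskip
{\bf The price of a matroid constraint.} After the sparsification method of \cite{MNST20}, exchange algorithms reached the ratio $s^{O(s)}$ \cite{BLPST22,BLPS22}. Bansal and Xu \cite{BX26} and Sun and Vondr\'ak \cite{SV26} then obtained $e^{O(s)}$ for partition matroids, and Bansal, Li, Singh and Xu \cite{BLSX26} gave a deterministic $e^{14s}$-approximation for all matroids. The last paper also observes that the counting algorithm of Chen and Liu \cite{CL26} makes the estimation bounds constructive. This gives a randomized $e^{2s+o(s)}$-approximation for all matroids.

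That route reaches the base $e$ only for matroids that support a real stable polynomial, because the sharp inequality of \cite{AO17} needs stability on the matroid side. It leaves open whether an arbitrary matroid constraint costs more than a cardinality constraint, either in the integrality gap or in the approximation ratio.

\subsection{Our Results}

We show that the base $e$ can be achieved for every matroid and every rank.

\begin{theorem}\label{thm:alg}
For every fixed $\varepsilon>0$ there is a randomized polynomial-time algorithm that, given a rational PSD matrix $A$ and an independence oracle for $M$, finds with probability at least $3/4$ a base $B$ with
\[
g(\one_B)\ge (e+\varepsilon)^{-s}\,\OPT .
\]
\end{theorem}

The algorithm rests on a sharp bound for the relaxation. Its logarithmic value $\REL$ is defined in Section~\ref{sec:relax}. The bound holds for all Lorentzian (completely log-concave) polynomials, a class that contains \eqref{eq:g}. With $0^0=1$, let
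\[
\kappa_{k,s}=\frac{k^k}{k!}\cdot\frac{(k-s)!}{(k-s)^{k-s}}<e^s .
\]

\begin{theorem}\label{thm:gap}
For every matroid of rank $k$ and every multiaffine Lorentzian polynomial $g$ of degree $1\le s\le k$,
\[
\OPT\le e^{\REL}\le \kappa_{k,s}\,\OPT .
\]
For $s=k$ the constant $\kappa_{k,k}=k^k/k!$ is best possible, and for determinants it is best possible up to a factor $e^{o(k)}$.
\end{theorem}

One consequence is that the Dvoretzky--Rogers lemma \cite{DR50} holds under any matroid constraint, with its original constant.

\begin{corollary}\label{cor:DR}
Let $v_1,\dots,v_n\in\R^k$ be unit vectors with $\sum_jp_jv_jv_j^\top=I$. If $p$ lies in the base polytope of a matroid $M$, then some base $B$ of $M$ satisfies $\det(\sum_{j\in B}v_jv_j^\top)\ge k!/k^k$.
\end{corollary}

Sharpness here refers to the relaxation; we prove no new hardness result. The exponent in the running time of Theorem~\ref{thm:alg} depends on $\varepsilon$, and the algorithm calls the approximation scheme of \cite{CL26} for mixed discriminants.

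\subsection{Technical Overview}

Take $s=k$. The algorithms of \cite{BX26,BLSX26} add a bounded convex term to the relaxation, so that the sum can be increased locally. The size of that term is the loss. Our argument has three different parts.

\emph{A potential for every face.} A face $\Gamma$ of the base polytope partitions $[n]$ into parts with integer ranks. We view a point $q\in\Gamma$ as a sum of $k$ probability vectors, called rows, with $r$ identical rows in a part of rank $r$. The polarization of $g$ assigns a value $W_\Gamma(q)$ to these rows. With one part, this is the relaxation minus $\log(k^k/k!)$. At a vertex, it is the logarithm of the true objective. By the Alexandrov--Fenchel inequality, passing to a smaller face cannot decrease it. So it suffices to reach a smaller face without loss. This cannot be done by local improvement, since $W_\Gamma$ may be strictly concave.

\emph{A marked row and a topological dimension count.} We fix a fractional coordinate $i$ and place all its mass in one marked row $u$, which may differ from the other rows. The resulting space of states is a disjoint union of simplices, called leaves, and the value is convex on each leaf. Thus there is always a way up. The difficulty is that when a part splits, $u$ must lie on one side of the split, and we do not know the splits in advance. We show that some choice of $u$ and of the moves works. The leaves of $\Gamma$ are indexed by a vector space of dimension less than $\dim\Gamma$, so the unreachable states have no homology in degree $\dim\Gamma-1$. If every choice failed, we could fill in unreachable chains face by face, and the last chain would contain a starting state. This reasoning is in the spirit of the topological colorful Helly theorem of Kalai and Meshulam \cite{KM05} and of the work of Aharoni and Berger \cite{AB06}.

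\emph{Finding the path.} We first reduce to $O(s/\varepsilon)$ fractional coordinates, adapting the potential of \cite{BX26}. We can then afford a small constant loss each time the dimension drops. If $i$ lies in a part of constant size, we guess a constant number of steps of the path. If it lies in a part of large rank, real stability shows that every choice of $u$ is good enough, and no guessing is needed.

\medskip
{\bf Organization.} Section~\ref{sec:program} defines the relaxation and the face potentials. Section~\ref{sec:process} proves that lossless paths exist and deduces the inequalities of Theorem~\ref{thm:gap}. Section~\ref{sec:algorithm} proves Theorem~\ref{thm:alg}. The tight examples are in Appendix~\ref{sec:tight}.

\section{The Geometric Program}\label{sec:program}

For $q\ge0$ and $x>0$, write $|q|=\sum_jq_j$ and $D(q\|x)=\sum_jq_j\log(q_j/x_j)$. The function $D$ is jointly convex. The vector $q|_P$ agrees with $q$ on $P$ and is zero elsewhere.

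\subsection{Polynomials and faces}

A nonzero homogeneous polynomial $f$ of degree $k$ with nonnegative coefficients is \emph{Lorentzian} if $f$ and all its iterated derivatives in nonnegative directions are log-concave or zero on the positive orthant. Its polarization is the symmetric multilinear form
\[
F(x^1,\dots,x^k)=\partial_{x^1}\cdots\partial_{x^k}f .
\]
Thus $F(x,\dots,x)=k!f(x)$, and $F(e_{b_1},\dots,e_{b_k})$ is the coefficient $f_B$ of the set $B=\{b_1,\dots,b_k\}$. A polynomial is \emph{stable} if it has no zero whose coordinates all lie in the open upper half-plane. All our stable polynomials are homogeneous with nonnegative coefficients. We use the following standard facts \cite{BH20,Wag11}.

\begin{enumerate}
\item[(F1)] If $f$ is Lorentzian, then $F(x,y,\dots)^2\ge F(x,x,\dots)F(y,y,\dots)$ whenever all arguments are nonnegative and the omitted ones agree.
\item[(F2)] The polynomial \eqref{eq:g} is stable, and stable polynomials are Lorentzian. Both classes, together with $0$, are closed under products, nonnegative linear substitutions and derivatives in nonnegative directions.
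\item[(F3)] If $h$ is stable, then $\partial_ih/h$ is nonincreasing in every coordinate on the positive orthant. Also $h+y\,\partial_ih$ is stable in $(x,y)$. Setting $x_i=0$ shows that $h|_{x_i=0}+x_i(\partial_ih)|_{x_i=0}$ is stable or zero.
\end{enumerate}

Let $\cP$ be the base polytope of $M$. For every face $\Gamma$ of $\cP$ there are a partition of $[n]$ into \emph{parts} $P_a$ and integer \emph{ranks} $r_a$ such that
\[
\aff\Gamma=\{q: q(P_a)=r_a\text{ for all }a\},\qquad \dim\Gamma=\sum_a(|P_a|-1).
\]
A smaller face has a finer partition, and a coordinate is constant on $\Gamma$ exactly when it forms a singleton part. We write $\Gamma(q)$ for the smallest face containing $q$. With an independence oracle, one can in polynomial time optimize over a face, find the partition of $\Gamma(q)$, and write $q$ as a convex combination of at most $n$ bases \cite{GLS88,Sch03}.

\subsection{The relaxation}\label{sec:relax}

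Let $g$ be Lorentzian of degree $s\le k$. Call a pair $(q,p)$ \emph{feasible} if $q\in\cP$, $0\le p\le q$ and $|p|=s$. With $\mathsf H$ the binary entropy, define
\[
G_g(p)=\inf_{x>0}\big[\log g(x)+D(p\|x)\big],\qquad
\Rel_g(q,p)=G_g(p)+\sum_jq_j\mathsf H(p_j/q_j),
\]
and let $\REL$ be the maximum of $\Rel_g$ over feasible pairs. The function $\Rel_g$ is concave, since $G_g(p)=\inf_z[\log g(p\circ e^z)-\ip pz]$, where $\circ$ is the entrywise product. For $s=k$ we have $p=q$, and this is the form given in \cite{BLSX26} to the programs of \cite{NS16,AO17}.

\begin{lemma}\label{lem:valid}
If $g$ is multiaffine, then $\REL\ge\log\OPT$.
\end{lemma}
\begin{proof}
Let $B$ be a base with $g(\one_B)>0$. Draw $S\subseteq B$ with probability proportional to its coefficient in $g$, and let $p$ be the mean of $\one_S$. Jensen's inequality gives $g(x)\ge g(\one_B)\prod_jx_j^{p_j}$. So $G_g(p)\ge\log g(\one_B)+\sum_jp_j\log p_j$. Since $\mathsf H(p_j)\ge-p_j\log p_j$, we get $\Rel_g(\one_B,p)\ge\log g(\one_B)$.
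\end{proof}

We next make all coefficients positive and raise the degree to $k$. For a small $\omega>0$, put
\begin{equation}\label{eq:f}
\tilde g(x)=g(x+\omega|x|\one),\qquad f(x)=\tilde g(x)\,\frac{|x|^{k-s}}{(k-s)!}.
\end{equation}
By (F2), $f$ is Lorentzian, and it is stable if $g$ is. Every monomial of degree $k$ has a positive coefficient in $f$. Moreover $\Rel_{\tilde g}\ge\Rel_g$, and $f_B\le\tilde g(\one_B)$ for every base $B$. From now on $F$ is the polarization of this $f$.

\subsection{A potential for every face}

For probability vectors $q^1,\dots,q^k$ on $[n]$, the \emph{rows}, define
\begin{equation}\label{eq:cW}
\cW(q^1,\dots,q^k)=\inf_{x^1,\dots,x^k>0}\Big[\log F(x^1,\dots,x^k)+\sum_lD(q^l\|x^l)\Big].
\end{equation}
The bracket does not change when some $x^l$ is multiplied by a positive scalar. Since $F$ is monotone, we may restrict $x^l$ to any set containing the support of $q^l$. Equal rows may be given equal vectors $x^l$, because the bracket is symmetric in them and convex in $(\log x^l)_l$.

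Normalizing each $|x^l|$ to $1$ shows that $\cW$ is finite. Apart from the continuous term $\sum_{l,j}q^l_j\log q^l_j$, it is an infimum of affine functions on a polytope. Hence it is continuous \cite[Theorem 10.2]{Roc70}.

The next lemma is a version of the averaging step behind the van der Waerden theorem \cite{Ego81} and its extensions by Gurvits \cite{Gur09}.

\begin{lemma}[Averaging]\label{lem:avg}
Let $\bar q$ be the average of the rows in a set $J\subseteq[k]$, and let $\theta\in[0,1]$. Replacing $q^l$ by $(1-\theta)q^l+\theta\bar q$ for all $l\in J$ does not increase $\cW$. This holds with any Lorentzian polynomial of degree $k$ in place of $f$.
\end{lemma}
\begin{proof}
First let $J=\{1,2\}$, and fix $x^1,\dots,x^k>0$. Rescale $x^1$ so that $F(x^1,x^1,\dots)=F(x^2,x^2,\dots)$. By (F1), both are at most $F(x^1,x^2,\dots)$. Now average $x^1,x^2$ in the same way as $q^1,q^2$. The new value of $F$ is a convex combination of these three numbers, so it does not increase. The sum of the two divergences does not increase, by convexity.

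For general $J$ and $\theta<1$, the averaging matrix is $\exp(-t\sum_{l<m}(e_l-e_m)(e_l-e_m)^\top)$ for some $t\ge0$, with the sum over pairs in $J$. By the Lie product formula, it is a limit of products of two-row averagings. The claim follows by continuity, also for $\theta=1$.

Finally, any Lorentzian polynomial is a decreasing limit of Lorentzian polynomials with positive coefficients, as in \eqref{eq:f}. Such a limit commutes with the infimum in \eqref{eq:cW}.
\end{proof}

For $q\in\Gamma$, let $W_\Gamma(q)$ be the value of $\cW$ when each part $P_a$ contributes $r_a$ rows equal to $q|_{P_a}/r_a$. Put $W(q)=W_{\Gamma(q)}(q)$. Lemma~\ref{lem:avg} and the definition give
\begin{equation}\label{eq:Wmono}
W_\Gamma(q)\le W(q)\quad\text{for }q\in\Gamma,\qquad\qquad W(\one_B)=\log f_B .
\end{equation}
In particular, $W$ is upper semicontinuous on $\cP$.

\begin{lemma}\label{lem:start}
Every feasible pair satisfies $W(q)\ge\Rel_{\tilde g}(q,p)-\log\kappa_{k,s}$.
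\end{lemma}
\begin{proof}
Averaging all the rows gives
\[
W(q)\ge\cW(q/k,\dots,q/k)=\inf_x\big[\log (k!f(x))+D(q\|x)\big]-k\log k .
\]
For every $x$ we have $\log\tilde g(x)\ge G_{\tilde g}(p)-D(p\|x)$. The log-sum inequality gives
\[
(k-s)\log|x|\ge(k-s)\log(k-s)-D(q-p\|x).
\]
Substitute both bounds and use $D(q\|x)-D(p\|x)-D(q-p\|x)=\sum_jq_j\mathsf H(p_j/q_j)$.
\end{proof}

\section{Continuous Process}\label{sec:process}

This section proves the following maximum principle.

\begin{theorem}\label{thm:max}
The maximum of $W$ over $\cP$ is attained at a vertex.
\end{theorem}

\subsection{Marked states}

Fix a coordinate $i$. Call a face $\Gamma$ \emph{live} if $q_i$ is not constant on it. Let $P$ be the part of a live face that contains $i$, and let $r$ be its rank. Then $|P|\ge2$ and $r\ge1$. The \emph{pools} of $\Gamma$ are the set $P\setminus\{i\}$, with multiplicity $r-1$, and each other part $P_a$, with multiplicity $r_a$. Pools of multiplicity zero are discarded.

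A \emph{state} is a pair $\xi=(u,w)$, where $u$ is a probability vector supported on $P$, and $w\in\R^n$ is supported on the pools and sums to the multiplicity on each pool. The state \emph{lies over} the point $\pi(\xi)=u+w\in\aff\Gamma$, whose $i$th coordinate is $u_i$. Let $X_\Gamma$ be the set of all states, and let
\[
Y_\Gamma=\{(u,w)\in X_\Gamma: w\ge0,\ u+w\in\Gamma\}.
\]
For $\xi\in Y_\Gamma$, let $V_\Gamma(\xi)$ be the value of $\cW$ on the marked row $u$ together with $m$ rows $w|_S/m$ for each pool $S$ of multiplicity $m$.

\begin{lemma}\label{lem:V}
Let $\Gamma'\subseteq\Gamma$ be live faces, and let $\xi\in Y_\Gamma$ lie over $q$.
\begin{enumerate}
\item[(a)] $X_{\Gamma'}\subseteq X_\Gamma$ and $Y_{\Gamma'}\subseteq Y_\Gamma$, and $V_\Gamma\le V_{\Gamma'}$ on $Y_{\Gamma'}$.
\item[(b)] $W_\Gamma(q)\le V_\Gamma(\xi)\le W_\Gamma(q)+1+\log r$.
\item[(c)] If $q_i=1$, then $V_\Gamma(\xi)\le W(q)$.
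\end{enumerate}
\end{lemma}
\begin{proof}
The inclusions hold because the partition of $\Gamma'$ refines that of $\Gamma$. In every inequality except the second one in (b), the rows on the left are obtained by averaging groups of rows on the right, so Lemma~\ref{lem:avg} applies.

For the remaining inequality, take any vectors $x^l$ for $W_\Gamma(q)$ that are equal within each part, and use them for $V_\Gamma(\xi)$. The bracket in \eqref{eq:cW} changes by
\[
\sum_{j\in P}\big(u_j\log u_j+w_j\log w_j-q_j\log q_j\big)+r\log r-(r-1)\log(r-1).
\]
The sum is nonpositive, and the rest is at most $1+\log r$.
\end{proof}

We may stop at a state where $i$ is integral and the mark can be removed without loss. For $b\in\{0,1\}$, define the sets of \emph{exits}
\[
E^b_\Gamma=\{\xi\in Y_\Gamma: u_i=b,\ V_\Gamma(\xi)\le W(\pi(\xi))\}.
\]

\begin{lemma}\label{lem:exits}
Each $E^b_\Gamma$ is compact, nonempty and contractible, and $E^b_{\Gamma'}\subseteq E^b_\Gamma$ for live $\Gamma'\subseteq\Gamma$.
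\end{lemma}
\begin{proof}
Compactness holds because $V_\Gamma$ is continuous and $W$ is upper semicontinuous. The inclusion follows from Lemma~\ref{lem:V}(a). By Lemma~\ref{lem:V}(c), $E^1_\Gamma$ is the nonempty convex set $\{(e_i,q-e_i):q\in\Gamma,\ q_i=1\}$.

For $q\in\Gamma$ with $q_i=0$, consider the balanced state $\bar\xi(q)=(q|_P/r,\ q-q|_P/r)$. Its value is $W_\Gamma(q)$, so it lies in $E^0_\Gamma$. By Lemma~\ref{lem:avg}, the segment from any $\xi\in E^0_\Gamma$ to $\bar\xi(\pi(\xi))$ stays in $E^0_\Gamma$. So $E^0_\Gamma$ deformation retracts onto the balanced states, which form a nonempty convex set.
\end{proof}

\subsection{Leaves}

For $j\in P$ and $\zeta\in\R^n$, let $\Lambda_j(\zeta)=\log F(e_j,\dots)$, where the other $k-1$ arguments are $m$ copies of $e^\zeta|_S$ for each pool $S$ of multiplicity $m$. This is a convex function of $\zeta$. Minimizing over the vector of the marked row in \eqref{eq:cW} gives
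\begin{equation}\label{eq:V}
V_\Gamma(u,w)=\inf_\zeta\Big[\sum_ju_j\Lambda_j(\zeta)-\ip w\zeta\Big]+\sum_jw_j\log w_j-c_\Gamma ,
\end{equation}
where $c_\Gamma$ is the sum of $m\log m$ over the pools.

We smooth this expression so that the infimum is attained. For $\eta>0$, let $\ell_\eta(t)$ equal $t\log t$ for $t\ge\eta$, continued by its tangent line for $t<\eta$. For every $w\in\R^n$, define
\begin{equation}\label{eq:Veta}
V^\eta_\Gamma(u,w)=\min_\zeta\Big[\sum_ju_j\Lambda_j(\zeta)-\ip w\zeta+\frac\eta2\|\zeta\|_2^2\Big]+\sum_j\ell_\eta(w_j)-c_\Gamma .
\end{equation}
Fix $K\ge1$ such that all numbers $F(e_{j_1},\dots,e_{j_k})$ lie in $[e^{-K},e^K]$.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $\sigma\in(0,1)$. If $\eta\le1/\poly(n,K,1/\sigma)$ for a suitable polynomial, then $|V^\eta_\Gamma-V_\Gamma|\le\sigma$ on $Y_\Gamma$.
\end{lemma}
\begin{proof}
Take $\zeta$ within $\sigma/4$ of the infimum in \eqref{eq:V}. We may assume that $e^\zeta$ sums to $1$ on each pool and that $\zeta$ vanishes outside the pools. Add $\beta=\sigma e^{-2K}/(8nk)$ to every entry of $e^\zeta$. Each $e^{\Lambda_j}$ was at least $e^{-K}$, and it grows by at most $e^K((1+n\beta)^k-1)\le\sigma e^{-K}/4$. The term $-\ip w\zeta$ does not grow, as $w\ge0$. So some $\zeta$ with $\|\zeta\|_\infty\le\log(1/\beta)$ is within $\sigma/2$ of the infimum. Finally, $|\ell_\eta(t)-t\log t|\le\eta$ for $t\ge0$.
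\end{proof}

The minimizer in \eqref{eq:Veta} is unique, depends continuously on $(u,w)$, and is characterized by
\begin{equation}\label{eq:leaf}
w=\sum_ju_j\nabla\Lambda_j(\zeta)+\eta\zeta .
\end{equation}
Let $Z_\Gamma$ be the space of vectors that are supported on the pools and sum to zero on each pool. Since $i$ belongs to no pool,
\begin{equation}\label{eq:dim}
\dim Z_\Gamma\le\dim\Gamma-1 .
\end{equation}
By homogeneity, $\nabla\Lambda_j$ is supported on the pools and sums to the multiplicity on each. Hence \eqref{eq:leaf} defines a homeomorphism $(u,\zeta)\mapsto(u,w)$ from $\Delta_P\times Z_\Gamma$ onto $X_\Gamma$, where $\Delta_P$ is the probability simplex on $P$.

A \emph{leaf} of $\Gamma$ is the set of states with a given $\zeta$. On a leaf, $w$ is an affine function of $u$. So a leaf is a simplex, the bracket in \eqref{eq:Veta} is affine on it, and \emph{$V^\eta_\Gamma$ is convex on every leaf}.

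\subsection{Two topological lemmas}

We use reduced singular homology with coefficients in $\mathbb Z_2$.

\begin{lemma}\label{lem:vanish}
Let $\Omega$ be a relatively open subset of $X_\Gamma$ that meets every leaf in a convex set. Then $\widetilde H_{\dim\Gamma-1}(\Omega)=0$.
\end{lemma}
\begin{proof}
View $\Omega$ inside $\Delta_P\times Z_\Gamma$, and let $O$ be its projection to $Z_\Gamma$, an open set. Near each point of $O$, a constant $u$ is a section of the projection. As the fibers are convex, a partition of unity combines these into a global section, and $\Omega$ deformation retracts onto it. So $\Omega$ is homotopy equivalent to $O$. An open subset of $\R^m$ has no reduced homology in degrees $m$ and above. This is trivial for $m=0$, and otherwise it is \cite[Proposition 3.29]{Hat02}. Now use \eqref{eq:dim}.
\end{proof}

The second lemma is a standard acyclic carrier argument.

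\begin{lemma}\label{lem:cover}
Let $Q$ be a polytope of positive dimension, let $p$ be in its relative interior, and let $\pi:X\to\aff Q$ be continuous. Suppose every nonempty face $\Sigma$ has a set $\Omega(\Sigma)\subseteq X$, and every proper nonempty face has a convex set $C(\Sigma)\subseteq\aff Q\setminus\{p\}$. Assume that both families increase with $\Sigma$, and that
\begin{enumerate}
\item[(i)] $\Omega(\Sigma)\ne\emptyset$ for vertices, and $\widetilde H_{\dim\Sigma-1}(\Omega(\Sigma))=0$ for all other faces;
\item[(ii)] $\Sigma\cup\pi(\Omega(\Sigma))\subseteq C(\Sigma)$ for proper faces.
\end{enumerate}
Then $p\in\pi(\Omega(Q))$.
\end{lemma}
\begin{proof}
Below, $\Sigma'$ ranges over the facets of $\Sigma$. By induction on dimension, choose chains $c_\Sigma$ in $\Omega(\Sigma)$ of dimension $\dim\Sigma$. For a vertex, take a point. Otherwise, require $\partial c_\Sigma=\sum c_{\Sigma'}$. The right side is a reduced cycle, because every ridge of $\Sigma$ lies in two facets and an edge has two ends. So (i) lets us continue.

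Let $b_\Sigma$ be the sum of the top simplices in the barycentric subdivision of $\Sigma$, so that $\partial b_\Sigma=\sum b_{\Sigma'}$. As $C(\Sigma)$ is convex, a second induction gives, for proper faces, chains $h_\Sigma$ in $C(\Sigma)$ with
\[
\partial h_\Sigma=\pi(c_\Sigma)+b_\Sigma+\sum h_{\Sigma'} .
\]
Sum over the facets of $Q$. The terms $h_{\Sigma'}$ cancel in pairs, so $\partial\pi(c_Q)$ and $\partial b_Q$ are homologous in $\aff Q\setminus\{p\}$. The cycle $\partial b_Q$ is not a boundary there. Hence $\pi(c_Q)$ meets $p$.
\end{proof}

\subsection{Progress Argument}

Let $p\in\cP$ have $0<p_i<1$, and put $\Gamma_0=\Gamma(p)$. A \emph{path from $p$} consists of live faces $\Gamma_0\supsetneq\Gamma_1\supsetneq\dots\supsetneq\Gamma_m$ and states $\xi_0,\dots,\xi_{m+1}$, where $\xi_0$ lies over $p$ and, for $0\le l\le m$,
\[
\xi_l,\xi_{l+1}\in Y_{\Gamma_l}\text{ lie on a common leaf of }\Gamma_l,\qquad
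V^\eta_{\Gamma_l}(\xi_{l+1})\ge V^\eta_{\Gamma_l}(\xi_l).
\]
Note that $m<n$. If $\eta$ and $\sigma$ are as in Lemma~\ref{lem:smooth}, then that lemma and Lemma~\ref{lem:V}(a) give
\begin{equation}\label{eq:path}
V_{\Gamma_l}(\xi_{l+1})\ge V_{\Gamma_0}(\xi_0)-2n\sigma\qquad(0\le l\le m).
\end{equation}

\begin{lemma}[Path lemma]\label{lem:path}
For every $\eta>0$, some path from $p$ ends at an exit, that is, $\xi_{m+1}\in E^0_{\Gamma_m}\cup E^1_{\Gamma_m}$.
\end{lemma}
\begin{proof}
Suppose not. Define a \emph{$\delta$-path} in the same way, with each $Y_\Gamma$ replaced by its closed $\delta$-neighborhood in $X_\Gamma$. A sequence of $\delta$-paths with $\delta\to0$ has a subsequence converging to a path, and the sets of exits are closed. So we can fix $\delta>0$ such that no $\delta$-path ends at an exit.

For a live face $\Gamma\subseteq\Gamma_0$, let $\cR_\Gamma$ be the compact set of endpoints of $\delta$-paths with last face $\Gamma$. Define the set of unreachable states
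\[
\Omega_\Gamma=\{\xi\in X_\Gamma:\operatorname{dist}(\xi,Y_\Gamma)<\delta\}\setminus\cR_\Gamma .
\]
These sets have four properties.
\begin{enumerate}
\item $E^0_\Gamma\cup E^1_\Gamma\subseteq\Omega_\Gamma$, by the choice of $\delta$.
\item $\Omega_{\Gamma'}\subseteq\Omega_\Gamma$ for live $\Gamma'\subsetneq\Gamma$. Indeed, if $\xi\in\Omega_{\Gamma'}$ were in $\cR_\Gamma$, we could extend its $\delta$-path by the face $\Gamma'$ and the step from $\xi$ to itself. This would put $\xi$ in $\cR_{\Gamma'}$.
\item $\widetilde H_{\dim\Gamma-1}(\Omega_\Gamma)=0$. Fix a leaf, and let $a$ be the least value of $V^\eta_\Gamma$ on its intersection with $\cR_\Gamma$, with $a=\infty$ if that is empty. The last step of a $\delta$-path can be redirected to any state of the leaf that lies in the neighborhood and has at least the same value. So $\Omega_\Gamma$ meets the leaf in the convex set $\{\operatorname{dist}(\cdot,Y_\Gamma)<\delta,\ V^\eta_\Gamma<a\}$, and Lemma~\ref{lem:vanish} applies.
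\item No state of $\Omega_{\Gamma_0}$ lies over $p$, because such a state is the endpoint of a trivial $\delta$-path.
\end{enumerate}

Choose $\theta>0$ with $\theta<p_i<1-\theta$, and let $Q=\Gamma_0\cap\{\theta\le q_i\le1-\theta\}$. Then $p$ is in the relative interior of $Q$. On a live face, $q_i$ takes every value in $[0,1]$, and on any other face it is $0$ or $1$. So $Q$ has exactly three nonempty faces for each live $\Gamma\subseteq\Gamma_0$. We assign sets to them as follows.
\[
\begin{array}{c|c|c}
\Sigma&\Omega(\Sigma)&C(\Sigma)\\\hline
\Gamma\cap Q&\Omega_\Gamma&\aff\Gamma\quad(\Gamma\ne\Gamma_0)\\
\Gamma\cap\{q_i=\theta\}&E^0_\Gamma&\aff\Gamma\cap\{q_i\le\theta\}\\
\Gamma\cap\{q_i=1-\theta\}&E^1_\Gamma&\aff\Gamma\cap\{q_i\ge1-\theta\}
\end{array}
\]
None of the sets $C(\Sigma)$ contains $p$, and $\dim(\Gamma\cap Q)=\dim\Gamma$. Properties 1--3 and Lemma~\ref{lem:exits} verify the hypotheses of Lemma~\ref{lem:cover}. Hence $p\in\pi(\Omega_{\Gamma_0})$, contradicting property 4.
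\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Among the maximizers of $W$, choose $p$ with $\dim\Gamma(p)$ smallest. Suppose some $p_i$ is fractional. By Lemma~\ref{lem:path}, \eqref{eq:path} and Lemma~\ref{lem:V}(b), for every $\sigma>0$ there is $q\in\Gamma(p)$ with $q_i\in\{0,1\}$ and $W(q)\ge W(p)-2n\sigma$. By upper semicontinuity, a limit point as $\sigma\to0$ is a maximizer in a smaller face. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap} and Corollary~\ref{cor:DR}]
The lower bound is Lemma~\ref{lem:valid}. By Lemma~\ref{lem:start}, Theorem~\ref{thm:max} and \eqref{eq:Wmono},
\[
e^{\REL}\le\kappa_{k,s}\max_Bf_B\le\kappa_{k,s}\max_B\tilde g(\one_B).
\]
Now let $\omega\to0$. Sharpness is shown in Appendix~\ref{sec:tight}.

In the corollary, $g(x)=\det(\sum_jx_jv_jv_j^\top)$ has $g(p)=1$ and $\partial_jg(p)=1$ for all $j$. Jensen's inequality gives $g(x)\ge\prod_j(x_j/p_j)^{p_j}$. So $\REL\ge G_g(p)\ge0$.
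\end{proof}

\section{Polynomial-time Discrete Dynamics}\label{sec:algorithm}

We now prove Theorem~\ref{thm:alg}. Here $g$ is the polynomial \eqref{eq:g}, so $f$ is stable. We may assume that $\OPT>0$ and that $\varepsilon\le1$ is rational. Fix the constants
\[
\tau=\varepsilon/400,\qquad\gamma=\tau^2,\qquad r_0=\lceil1/\gamma\rceil,\qquad L=\lceil r_0/\gamma\rceil .
\]
Polynomial bounds refer to the input length, and their exponents may depend on $\varepsilon$.

\subsection{Initialization}\label{sec:init}

Since $\OPT\ge2^{-\poly}$, we can choose $\omega=2^{-\poly}$ in \eqref{eq:f} so that every base satisfies
\begin{equation}\label{eq:omega}
f_B\le\tilde g(\one_B)\le g(\one_B)+\tau e^{-2s}\OPT .
\end{equation}
Then $K$ is polynomial. We evaluate $F$ with the following result.

\begin{theorem}[{\cite[Corollary C.13]{CL26}}]\label{thm:fpras}
There is a fully polynomial randomized approximation scheme for the mixed discriminant $\partial_{t_1}\cdots\partial_{t_m}\det(\sum_lt_lX_l)$ of rational PSD matrices $X_1,\dots,X_m$ of order $m$.
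\end{theorem}

Factor $A=T^\top\Theta T$ over the rationals, with $\Theta$ a positive diagonal matrix of order $d$. Let $X(x)=T\diag(x+\omega|x|\one)T^\top$. Then $\tilde g(x)$ is $\det\Theta$ times the coefficient of $t^s$ in $\det(\Theta^{-1}+tX(x))$. So, up to a known factor, $F(x^1,\dots,x^k)$ is a mixed discriminant. For $k\le d$, the matrices are the $X(x^l)$ and $d-k$ copies of $\Theta^{-1}$. For $k>d$, they are the $X(x^l)\oplus|x^l|I_{k-d}$. We make polynomially many calls to Theorem~\ref{thm:fpras}, amplified so that all succeed with probability at least $3/4$.

Thus $\Lambda_j$ and its gradient, whose entries are ratios of values of $F$, can be computed to any inverse-polynomial accuracy. This gradient is the mean of a random vector of norm at most $k$, and the Hessian is its covariance. So for inverse-polynomial $\eta$, the problem \eqref{eq:Veta} is smooth and strongly convex with polynomial parameters. For polynomially bounded $w$, its minimizer has polynomial norm, has a polynomial Lipschitz constant in $(u,w)$, and is found to any inverse-polynomial accuracy by gradient descent.

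The functions $W_\Gamma$ and $G_{\tilde g}$, and the function $U_\Gamma$ of Section~\ref{sec:large}, have formulas of the same form as \eqref{eq:V}. Lemma~\ref{lem:smooth} and the preceding paragraph apply to them with the same proofs. In particular, for any inverse-polynomial $\sigma$, they can be evaluated to within $\sigma$, and a small enough inverse-polynomial move changes them by at most $\sigma$.

We round all directions of movement to polynomially many bits inside the relevant rational subspace. So the iterates lie exactly in $\cP$ and have polynomial length.

The algorithm starts by maximizing the concave function $\Rel_{\tilde g}$ to within $\tau$ by the ellipsoid method. Here $\tilde g$ and its derivatives can be evaluated exactly. By Lemma~\ref{lem:valid}, this gives a feasible pair with $\Rel_{\tilde g}(q^0,p^0)\ge\log\OPT-\tau$.

\subsection{Reducing the support}

The next step uses the capped quadratic potential and dimension count of \cite{BX26}; see also \cite{BLSX26}. We lower the cap so that the loss is a small multiple of $s$.

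\begin{lemma}\label{lem:sparse}
In polynomial time we can find a feasible pair $(q,p)$ such that $q$ has at most $20s/\tau$ fractional coordinates and $\Rel_{\tilde g}(q,p)\ge\Rel_{\tilde g}(q^0,p^0)-24\tau s$.
\end{lemma}
\begin{proof}
Write $p^0=\theta\circ q^0$ with $\theta\in[0,1]^n$. We move $q$ in $\{q\in\cP:\ip\theta q=s\}$ and keep $p=\theta\circ q$. Put $y=(1-\beta)p+\beta(s/n)\one$ and
\[
G^\eta(y)=\min_\zeta\Big[\log\tilde g(e^\zeta)-\ip y\zeta+\frac\eta2\|\zeta\|_2^2\Big]+\sum_jy_j\log y_j .
\]
Choose inverse-polynomial $\beta$, and then $\eta$, so that $G^\eta(y)$ is within $\tau$ of both $G_{\tilde g}(y)$ and $G_{\tilde g}(p)$. Let $\psi(t)=5t^2$ for $t\le2\tau$, continued by its tangent line, so that $0\le\psi(t)\le20\tau t$ for $t\geq 0$. We increase
\[
\Psi(q)=G^\eta(y)+\sum_jq_j\mathsf H(\theta_j)+\sum_j\psi(y_j)+\frac\tau n\|q\|_2^2 .
\]

\emph{The Hessian.} At the minimizer $\zeta$, let $\mu$ be the gradient of $\log\tilde g(e^\zeta)$, and write its Hessian as $\diag(\mu)-N$. Log-concavity gives $N\succeq0$, and $\partial_j^2\tilde g\ge0$ gives $N_{jj}\le\mu_j^2$. With $J=\diag(\mu)+\eta I$,
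\[
\nabla^2G^\eta(y)=\diag(y)^{-1}-(J-N)^{-1}.
\]
We have $y-\mu=\eta\zeta$ and $\frac\eta2\|\zeta\|_2^2\le G^\eta(y)-G_{\tilde g}(y)\le1$, so $\|y-\mu\|_2\le\sqrt{2\eta}$. Since $y_j\ge\beta/n$, a small enough $\eta$ ensures $J^{-1}\preceq\diag(y)^{-1}+I$.

The matrix $J^{-1/2}NJ^{-1/2}$ has trace at most $|\mu|=s$, so at most $2s$ of its eigenvalues exceed $1/2$. The others satisfy $1/(1-\lambda)\le1+2\lambda$. Hence, for $z$ in a subspace of codimension at most $2s$,
\begin{equation}\label{eq:hess}
z^\top\nabla^2G^\eta(y)z\ge-\|z\|_2^2-2z^\top N'z,\qquad N'=J^{-1}NJ^{-1}.
\end{equation}
The matrix $N'$ is PSD with diagonal entries at most $1$.

\emph{A direction.} Suppose the set $S$ of fractional coordinates has size $m>20s/\tau$. Then $\dim\Gamma(q)\ge m/2$. Consider directions $\nu$ parallel to $\Gamma(q)$, and put $z=(1-\beta)\theta\circ\nu$. Require that
\begin{enumerate}
\item $\ip\theta\nu=0$, and $\nu_j=0$ whenever $y_j>\tau$;
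\item $z$ lies in the subspace of \eqref{eq:hess};
\item $z$ is orthogonal to the eigenvectors of $N'_{S,S}$ with eigenvalue above $4$.
\end{enumerate}
These are at most $1+s/\tau+2s+m/4<m/2$ linear conditions, so a unit vector $\nu$ satisfies them. The second derivative of $\Psi$ along $\nu$ is at least $(-9+10)\|z\|_2^2+2\tau/n$.

\emph{The steps.} An eigenvector computation finds a direction parallel to $\Gamma(q)$ that satisfies condition 1 and has normalized second derivative at least $\tau/n$. Choose the sign that makes the first derivative nonnegative, up to numerical error. Along it, the third derivative is polynomially bounded over an inverse-polynomial distance. So a suitable inverse-polynomial step either increases $\Psi$ by an inverse polynomial, or stops at a smaller face with negligible loss. The second case occurs at most $n$ times, and $\Psi$ has polynomial range. Hence the process ends in polynomial time.

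The last two terms of $\Psi$ sum to at most $20\tau s+\tau$. Smoothing costs at most $2\tau$, and numerical errors cost at most $\tau$.
\end{proof}

By Lemma~\ref{lem:start}, we now have a point $q$ with at most $n_0=20s/\tau$ fractional coordinates and
\begin{equation}\label{eq:after}
W(q)\ge\log\OPT-s-25\tau s .
\end{equation}

\subsection{Progress in small parts}

\begin{lemma}[Search]\label{lem:search}
Let $p\in\cP$ have a fractional coordinate $i$ whose part in $\Gamma_0=\Gamma(p)$ has at most $L$ elements. Let $c$ be the minimum of $V_{\Gamma_0}$ over the states of $Y_{\Gamma_0}$ lying over $p$. In polynomial time we can find a point $q$ in a proper face of $\Gamma_0$ with
\[
W(q)\ge c-\gamma\big(\dim\Gamma_0-\dim\Gamma(q)\big).
\]
\end{lemma}
\begin{proof}
Let $\sigma=\gamma/(4n)$, take an inverse-polynomial $\eta$ from Lemma~\ref{lem:smooth}, and fix a path given by Lemma~\ref{lem:path}. Write $\xi_l=(u^l,w^l)$ and $p^l=\pi(\xi_l)$. By \eqref{eq:path}, Lemma~\ref{lem:V}(b) and the definition of an exit,
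\begin{equation}\label{eq:points}
W(p^{m+1})\ge c-\gamma/2,\qquad W(p^l)\ge c-\gamma/2-1-\log L\quad(1\le l\le m).
\end{equation}
We follow at most $m_0=\lceil(2+\log L)/\gamma\rceil$ steps of this path by enumeration.

\emph{Following a step.} The partition and ranks of $\Gamma_l$ determine the functions $\Lambda_j$. Given these, $\xi_l$ determines $\zeta$, and then $u^{l+1}$ determines $w^{l+1}$ through \eqref{eq:leaf}. By Section~\ref{sec:init}, this map can be computed to inverse-polynomial accuracy and has a polynomial Lipschitz constant. Also $w^0=p-u^0$. Each $u^l$ has at most $L$ nonzero entries, all in a known set, and $m_0$ is a constant. So for any inverse-polynomial $\delta$, we can guess the vectors $u^l$ from grids of polynomial size and recover each $p^l$ with $l\le m_0$ to within $\delta$ in $\ell_1$, provided we know the earlier partitions.

\emph{Producing a candidate.} From the approximation of $p^l$, find a point of $\Gamma_0$ within $2\delta$ of $p^l$. Write it as a convex combination of at most $n$ bases, discard those of weight at most $2\delta$, and renormalize. Call the result $q^l$. A rank inequality that is tight at $p^l$ had slack at most $2\delta$, so by integrality it is tight at every base we kept. Hence $q^l\in\Gamma(p^l)$. Also $\|q^l-p^l\|_1=O(n^2\delta)$. For small enough $\delta$, continuity of $W_{\Gamma(p^l)}$ and \eqref{eq:Wmono} give $W(q^l)\ge W(p^l)-\gamma/4$.

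\emph{Stopping or continuing.} Suppose $l=m+1$, or $\dim\Gamma(q^l)\le\dim\Gamma_0-m_0$. Then by \eqref{eq:points}, $q^l$ satisfies the conclusion with $\gamma/4$ to spare. Otherwise $\Gamma(q^l)\subseteq\Gamma_l\subseteq\Gamma_0$ and the two outer dimensions differ by less than $m_0$. In particular $l<m_0$. The partition of $\Gamma_l$ lies between two known partitions, which leaves at most $(2m_0)^{2m_0}$ possibilities. We guess it, read its ranks from $q^l$, and take the next step.

There are polynomially many sequences of guesses. Among all candidates $q$ that lie in a proper face of $\Gamma_0$, return one that maximizes $W(q)-\gamma\dim\Gamma(q)$, evaluated to within $\gamma/8$.
\end{proof}

\subsection{Progress in large parts}\label{sec:large}

In a large part we cannot enumerate the marked row. We use a potential that does not depend on it. Let $f^\flat=f|_{x_i=0}+x_i(\partial_if)|_{x_i=0}$, which is stable by (F3), and define $W^\flat_\Gamma$ from $f^\flat$ as $W_\Gamma$ was defined from $f$. For a live face $\Gamma$ and $q\in\Gamma$, write $t=q_i$ and put
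\[
U_\Gamma(q)=W^\flat_\Gamma(q)+\phi(t),\qquad\phi(t)=t+(1-t)\log(1-t).
\]
The function $\phi$ increases from $\phi(0)=0$ to $\phi(1)=1$.

For $x$ with $x_i=0$ and all other entries positive, let $F_0(x)$ be $F$ evaluated at $r_a$ copies of $x|_{P_a}$ for each part. Let $F_1(x)$ be the same with one copy of $x|_P$ replaced by $e_i$. If $x_i$ is allowed to be positive, the polarization of $f^\flat$ at these arguments is $F_0+rx_iF_1$. Minimizing over $x_i$ gives
\begin{equation}\label{eq:U}
U_\Gamma(q)=\inf_x\Big[(1-t)\log F_0(x)+t\log F_1(x)+\sum_{j\ne i}q_j\log\frac{q_j}{r_{(j)}x_j}\Big]+t ,
\end{equation}
where $r_{(j)}$ is the rank of the part containing $j$, and parts of rank zero are omitted.

\begin{lemma}\label{lem:U}
Let $\Gamma'\subseteq\Gamma$ be live faces, and let $q\in\Gamma$.
\begin{enumerate}
\item[(a)] $U_\Gamma\le U_{\Gamma'}$ on $\Gamma'$.
\item[(b)] $W_\Gamma(q)\le U_\Gamma(q)\le W_\Gamma(q)+\phi(t)$.
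\item[(c)] $V_\Gamma(\xi)\ge U_\Gamma(q)-1/r$ for every $\xi\in Y_\Gamma$ over $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Lemma~\ref{lem:avg} for $f^\flat$. The upper bound in (b) holds because $f^\flat\le f$ coefficientwise.

Fix $x$ as in \eqref{eq:U}. For $y$ supported on $P$, let $h(y)$ be $F$ evaluated at $r$ copies of $y$ and $r_a$ copies of $x|_{P_a}$ for each other part. By (F2), $h$ is stable, hence log-concave. At $y=x|_P$ we have $h=F_0(x)$ and $\partial_jh=re^{\Lambda_j}$, where $\Lambda_j$ is evaluated at $\zeta=\log x$ and $e^{\Lambda_i}=F_1(x)$.

For the lower bound in (b), log-concavity gives $h(x|_P+\lambda e_i)\le F_0\exp(r\lambda F_1/F_0)$. Take $r\lambda=tF_0/F_1$ and use the vector $x+\lambda e_i$ in the definition of $W_\Gamma(q)$. This bounds $W_\Gamma(q)$ by the expression in \eqref{eq:U} at $x$.

For (c), let $\xi=(u,w)$. Put $y_j=u_jF_0(x)/(re^{\Lambda_j})$ for $j\in P\setminus\{i\}$, and $y_j=0$ otherwise. Log-concavity gives $F_0(x+y)\le e^{1-t}F_0(x)$. By (F3), $F_1/F_0$ is nonincreasing in the coordinates of $P$, so also $F_1(x+y)\le e^{1-t}F_1(x)$. For $j\in P\setminus\{i\}$, the log-sum inequality gives
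\[
q_j\log\frac{q_j}{r(x_j+y_j)}\le u_j\big(\Lambda_j-\log F_0(x)\big)+w_j\log\frac{w_j}{rx_j}.
\]
Using $x+y$ in \eqref{eq:U}, we obtain
\[
U_\Gamma(q)\le1+\sum_{j\in P}u_j\Lambda_j+\sum_{j\ne i}w_j\log\frac{w_j}{r_{(j)}x_j}.
\]
By \eqref{eq:V}, the infimum of the right side over $x$ is $V_\Gamma(\xi)+1+(r-1)\log(1-1/r)$, where the last term is $0$ for $r=1$. This is at most $V_\Gamma(\xi)+1/r$.
\end{proof}

\begin{lemma}[Line move]\label{lem:line}
Let $q_i$ be fractional, $\Gamma=\Gamma(q)$ and $\lambda\in\{0,1\}$. In polynomial time we can find $q'$ in a proper face of $\Gamma$ with
\[
U_\Gamma(q')-\lambda q'_i\ge U_\Gamma(q)-\lambda q_i-\gamma/n .
\]
\end{lemma}
\begin{proof}
Put $x_j=e^{\zeta_j}$ for $j\ne i$, and smooth \eqref{eq:U} as in \eqref{eq:Veta}, with error at most $\gamma/(4n)$. Let $\zeta$ be the minimizer at $q$. With gradients taken in $\zeta$, the points
\[
te_i+(1-t)\nabla\log F_0+t\,\nabla\log F_1+\eta\zeta,\qquad t\in[0,1],
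\]
all have the same minimizer. They form a segment in $\aff\Gamma$ through $q$, on which the smoothed $U_\Gamma-\lambda t$ is convex. Its intersection with $\Gamma$ has both ends in proper faces, and one of them is at least as good as $q$.

In the computation we follow an approximate direction that is parallel to $\Gamma$ and has $i$th coordinate $1$. The smoothed function is Lipschitz, also at points outside $\Gamma$ with $t\in[0,1]$, so the extra error can be made smaller than $\gamma/(2n)$.
\end{proof}

By Lemma~\ref{lem:U}(a), we can repeat line moves while $i$ stays fractional. There are fewer than $n$ of them, so $U-\lambda q_i$ drops by at most $\gamma$ in total.

\subsection{The Final Algorithm}

Start from the point in \eqref{eq:after}. While $q$ is fractional, choose a part $P$ of $\Gamma(q)$ with $|P|\ge2$, let $r$ be its rank, and choose $i\in P$ with $q_i$ smallest. Write $W^{\rm old}$ for the current value of $W$. An iteration has three cases.

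{\bf Case 1: $|P|\le L$.} Apply Lemma~\ref{lem:search}. By Lemma~\ref{lem:V}(b), $c\ge W^{\rm old}$.

{\bf Case 2: $|P|>L$ and $r<r_0$.} Here $q_i\le r_0/L\le\gamma$. Make line moves with $\lambda=1$ until $q_i\in\{0,1\}$. At the start, $U-q_i\ge W^{\rm old}-\gamma$. At the end, $\phi(q_i)=q_i$, so Lemma~\ref{lem:U}(b) and \eqref{eq:Wmono} give $W(q)\ge W^{\rm old}-2\gamma$.

{\bf Case 3: $|P|>L$ and $r\ge r_0$.} Make line moves with $\lambda=0$ until the part containing $i$ has rank less than $r_0$. This happens at the latest when $q_i$ becomes integral. Let $\Gamma$ be the face in which the last move was made. Then $U_\Gamma(q)\ge W^{\rm old}-\gamma$. The part of $i$ in $\Gamma$ has rank at least $r_0$, so Lemma~\ref{lem:U}(c) gives
\begin{equation}\label{eq:robust}
V_\Gamma(\xi)\ge W^{\rm old}-2\gamma\qquad\text{for all }\xi\in Y_\Gamma\text{ over }q .
\end{equation}
There are four outcomes.
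\begin{itemize}
\item If $q_i=0$, then $W(q)\ge W^{\rm old}-\gamma$ by Lemma~\ref{lem:U}(b).
\item If $q_i=1$, then $W(q)\ge W^{\rm old}-2\gamma$ by \eqref{eq:robust} and Lemma~\ref{lem:V}(c).
\item If $q_i$ is fractional and its new part has at most $L$ elements, apply Lemma~\ref{lem:search}. By \eqref{eq:robust} and Lemma~\ref{lem:V}(a), $c\ge W^{\rm old}-2\gamma$.
\item Otherwise, end the iteration and call it \emph{costly}. By Lemma~\ref{lem:U}(b), $W(q)\ge W^{\rm old}-\gamma-1$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Every iteration takes polynomial time and lowers $\dim\Gamma(q)$, which is at most $n_0$ at the start. Apart from the extra unit in costly iterations, the loss in $W$ is at most $3\gamma$ times the drop in dimension.

A costly iteration creates a part with more than $L$ elements and rank less than $r_0$, out of a part of rank at least $r_0$. Partitions only get finer, so the parts created in this way are pairwise disjoint. They consist of coordinates that were fractional at the start. Hence there are at most $n_0/L\le\gamma n_0$ costly iterations.

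The total loss is therefore at most $4\gamma n_0=80\tau s$. By \eqref{eq:after} and \eqref{eq:Wmono}, the final base satisfies
\[
f_B\ge e^{-(1+105\tau)s}\,\OPT\ge e^{-2s}\,\OPT .
\]
By \eqref{eq:omega}, $g(\one_B)\ge(1-\tau)f_B\ge e^{-(1+107\tau)s}\OPT$. Finally, $e^{1+107\tau}\le e+\varepsilon$.
\end{proof}

\appendix
\section{Tightness of the gap}\label{sec:tight}

Both examples use the uniform matroid and $s=k$. They are standard, and we include them for completeness. For this matroid,
\[
e^{\REL}\ge g\big((k/n)\one\big).
\]
Indeed, let $p$ maximize $g$ on $\{x\ge0:|x|=k\}$. The optimality conditions give $p_j\partial_jg(p)/g(p)=p_j$. As $g$ is multiaffine, this implies $p_j\le1$, so $p\in\cP$. Jensen's inequality gives $g(x)\ge g(p)\prod_j(x_j/p_j)^{p_j}$, so $G_g(p)\ge\log g(p)$.

Let $g$ be the $k$th elementary symmetric polynomial, which is stable. Then $\OPT=1$ and $e^{\REL}\ge\binom nk(k/n)^k$. This tends to $k^k/k!$ as $n\to\infty$.

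For determinants, take $n=k^2$ independent standard Gaussian vectors in $\R^k$. With probability $1-o(1)$, $\frac1n\sum_jv_jv_j^\top\succeq(1-o(1))I$, so $e^{\REL}\ge k^ke^{-o(k)}$. For a fixed base, $g(\one_B)$ is a product of independent chi-squared variables with $1,\dots,k$ degrees of freedom. Its $m$th moment is therefore at most $\prod_{j\le k}(j+2m)^m$. Take $m=\lceil\sqrt k\rceil$. By Markov's inequality and a union bound, with probability at least $1/2$,
\[
\OPT\le(2n^k)^{1/m}\prod_{j\le k}(j+2m)=k!\,e^{o(k)} .
\]

\end{document}
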